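\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cO}{{\mathcal O}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}

\begin{document}
\title[Geodesics of high index in generic metrics]
{Simple closed geodesics of arbitrarily high Morse index in generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generic smooth metric near a flat two-torus has simple
closed geodesics of every Morse index.  This disproves the conjectured
index bound for generic metrics on surfaces.  The bound also fails for
some real-analytic metrics.  The generic result extends to embedded
minimal hypertori in every dimension.
\end{abstract}

\maketitle

\section{Introduction.}
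Does the topology of an embedded minimal surface control its Morse
index?  The question comes from the approach of Pitts and Rubinstein
\cite{PRu} to the spherical space form problem.  The answer is yes in
positive Ricci curvature \cite{CSc} and no in general.  Hass, Norbury and
Rubinstein \cite{HNR} found metrics with minimal spheres of unbounded
index.  Colding and Hingston \cite{CH1} did the same for minimal tori,
and for simple closed geodesics on surfaces.  All of these metrics are
special, and a bound was still expected for a generic metric.  Colding
and De Lellis \cite{CDL} conjectured one for sequences of fixed genus
whose limits are smooth laminations, and pointed to the corresponding
conjecture for geodesics in its support.  Limits of simple geodesics are
always smooth, so that conjecture reads: \emph{for a generic metric on a
closed surface, the simple closed geodesics have bounded Morse index.}
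Colding and Hingston \cite{CH2} proved results in this direction for
laminations whose leaves end on closed geodesics.  In this paper we
disprove the conjecture.

Our geodesics accumulate on a foliation with no closed leaves.  Such
foliations survive perturbation of the metric, by a theorem of Moser
\cite{Mos}.  We tilt the foliation until its leaves close up, arranging
that their turns are spaced very unevenly.  Each turn that lies far from
its neighbours can then be made unstable by an arbitrarily small change
of metric.

Throughout, spaces of metrics carry the $C^\infty$ topology, and a
property is \emph{generic} in an open set if it holds on a countable
intersection of open dense subsets.

\begin{thm}\label{th:geod}
    There is an open set of metrics on the two-torus, containing every
    flat metric and every torus of revolution, in which a generic metric
    has infinitely many nondegenerate simple closed geodesics of each
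    Morse index $k\geq0$.
\end{thm}

Consequently no residual set of metrics on the torus has the conjectured
bound.  Adding a generic hypothesis, such as the bumpy condition, cannot
restore it.  Neither can regularity of the metric.

\begin{thm}\label{th:analytic}
    Arbitrarily close to any flat metric on the two-torus there are
    real-analytic metrics with simple closed geodesics of arbitrarily
    large Morse index.
\end{thm}

Theorem~\ref{th:geod} is the first case of a more precise statement.  Let
$T^n=\bbR^n/\bbZ^n$ with $n\geq2$.  By a \emph{minimal torus} we mean an
embedded minimal hypersurface diffeomorphic to $T^{n-1}$, which for $n=2$
is a simple closed geodesic.  A vector $\alpha\in\bbR^{n-1}$ is
\emph{Diophantine} if there are $c,\tau>0$ such that
$|q\alpha-m|\geq cq^{-\tau}$ for all integers $q\geq1$ and all
$m\in\bbZ^{n-1}$.  A foliation of $T^n$ is Diophantine if it is given by
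$du=\alpha\cdot d\xi$, for such an $\alpha$, in some smooth coordinates
$(\xi,u)\in T^{n-1}\times T^1$.

\begin{thm}\label{th:main}
    Let $\cU$ be the set of metrics on $T^n$ that have a Diophantine
    foliation with minimal leaves.  It is open and contains all flat
    metrics.  Fix any function $F$ on the positive integers.  A generic
    metric in $\cU$ has the following properties.
    \begin{enumerate}
    \item[(a)] For every sequence of integers $k_j\geq0$ there are
    nondegenerate minimal tori $\Sigma_j$ of index $k_j$ that converge
    smoothly to a Diophantine minimal foliation.
    \item[(b)] For infinitely many $A$ there are at least $F(A)$ strictly
    stable minimal tori of volume less than $A$.
    \end{enumerate}
\end{thm}

Every leaf of the limit in (a) is stable, so the index cannot be read off
from the limit.  For $n=3$, part (a) also contradicts the conjecture of
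\cite{CDL}.  Part (b) contrasts with the polynomial growth of simple
closed geodesics on a hyperbolic surface \cite{Mir}.  We do not settle the
conjecture on surfaces other than the torus, nor for measure-theoretic
notions of genericity.

In the recent preprint \cite{RP3}, catenoidal necks give an open set of
metrics on $\bbR P^3$ whose lifts contain minimal spheres of unbounded
index.  That mechanism needs the curvature of the surfaces to blow up, so
it has no counterpart for geodesics.  The use of many unstable passages
between stable ones is in the spirit of \cite{CH1}.  The idea of turning a
Diophantine invariant circle into a circle of periodic points, in order to
prove a generic statement, was used for area-preserving maps by Asaoka
\cite{Asa}, following Kaloshin's work on fast growth \cite{Kal}.

\section{The tilting construction.}
Let $\Sigma$ be a closed minimal hypersurface with unit normal $\nu$.  The
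second variation of volume in the direction $h\nu$ is
\[
Q(h)=\int_\Sigma|\nabla h|^2-\bigl(|A_\Sigma|^2+{\rm Ric}(\nu,\nu)\bigr)h^2 .
\]
The index and nullity of $\Sigma$ are those of $Q$.  It is
\emph{nondegenerate} if the nullity is zero, and \emph{strictly stable} if
$Q$ is positive definite.  If $\phi$ is a positive Jacobi field on
$\Sigma$, then integration by parts gives
\begin{equation}\label{eq:ground}
    Q(\phi v)=\int_\Sigma\phi^2|\nabla v|^2 .
\end{equation}

The mean curvature of the leaves of a foliation is the divergence of
their unit normal field.  We can therefore move the leaves and keep them
minimal, provided that we change neither the normal field nor the volume
form.  This is an explicit form of Sullivan's criterion \cite{Sul}.

\begin{lemma}\label{th:tilt}
    Let $\nu$ be the unit normal field of a minimal foliation of
    $(T^n,g)$.  For a one-form $\beta$ with $\beta(\nu)>0$ put
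    \[
    g[\beta]=g-\nu^\flat\otimes\nu^\flat
    +\frac{\beta\otimes\beta}{\beta(\nu)^2},\qquad \nu^\flat=g(\nu,\cdot).
    \]
    This is a metric that depends continuously on $\beta$, and it equals
    $g$ when $\ker\beta=\nu^\perp$.  If $\ker\beta$ is tangent to a
    foliation, then its leaves are minimal for $g[\beta]$, with unit
    normal $\nu$.
\end{lemma}
\begin{proof}
    Put $b=\beta/\beta(\nu)$.  On each tangent space $g[\beta]$ is the
    pullback of $g$ by the linear map
    $Z\mapsto Z+(b(Z)-\nu^\flat(Z))\nu$.  This map fixes $\nu$, has
    determinant one, and sends $\ker\beta$ to $\nu^\perp$.  Hence $\nu$ is
    the unit normal of $\ker\beta$ for $g[\beta]$, and the two metrics
    have the same volume form.  The divergence of $\nu$ is therefore still
    zero.
\end{proof}

As a first application we close up the leaves, as in Tischler's theorem
\cite{Tis}.  Suppose that the minimal foliation is $du=\alpha\cdot d\xi$.
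Take $\beta=\pm(du-\alpha'\cdot d\xi)$ with $\alpha'$ rational and close
to $\alpha$.  Then $\beta$ is a multiple of a primitive integral form.
After a change of coordinates in $GL_n(\bbZ)$ this form is $dx$, where
\[
(x,y,w)\in T^1\times T^1\times T^{n-2}.
\]
The coordinate $w$ is absent when $n=2$.  We call a metric \emph{fibred}
if in some such coordinates the tori $x={\rm constant}$ are minimal.  We
have proved the following.

\begin{lemma}\label{th:close}
    A metric with a Diophantine minimal foliation $\cF$ is a limit of
    fibred metrics, whose fibres have tangent planes converging uniformly
    to those of $\cF$.\qed
\end{lemma}

Our second change of metric keeps a single hypersurface minimal and
alters its second variation.

\begin{lemma}\label{th:conformal}
    If $f$ and $df$ vanish along a closed minimal hypersurface $\Sigma$,
    then $\Sigma$ is minimal for $e^{2f}g$, with second variation
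    \[
    Q(h)+(n-1)\int_\Sigma\nabla^2f(\nu,\nu)\,h^2 .
    \]
    Every smooth function on $\Sigma$ is of the form
    $(n-1)\nabla^2f(\nu,\nu)$ for such an $f$.
\end{lemma}
\begin{proof}
    The volume element of the normal graph of $th$ is multiplied by
    \[
    e^{(n-1)f}=1+\tfrac12(n-1)t^2h^2\,\nabla^2f(\nu,\nu)+O(t^3).
    \]
    For the last statement, multiply the square of the distance to
    $\Sigma$ by a suitable function supported near $\Sigma$.
\end{proof}

\section{A leaf of large index.}\label{sec:leaf}
We now tilt a fibred metric a second time.  The new leaves drift across
the old fibres, and nearly stop at $k$ of them.  Their turns crowd
together near these $k$ fibres, but keep a definite distance apart in the
$k$ regions between.  Each of those regions will contribute to the index.

\begin{prop}\label{th:leaf}
    Let $g$ be fibred, let $\cV$ be an open neighbourhood of $g$, and let
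    $k\geq1$.  There are an embedded torus $\Sigma$ and a path of metrics
    in $\cV$, for all of which $\Sigma$ is minimal, such that its index is
    zero at the start and at least $k$ at the end.  The tangent planes of
    $\Sigma$ can be taken arbitrarily close to those of the fibres.
\end{prop}
\begin{proof}
    We choose four parameters in the order $\delta,\epsilon,T,p$.  The
    positive constants $c$ and $C$ may depend on $g,k,\delta$, but not on
    $\epsilon,T,p$.

    Let $\nu$ be the unit normal of the fibres with $dx(\nu)>0$.  For
    $0\leq\eta\leq1$ put
    \[
    \psi(x)=\delta\,(\eta+\sin^2\pi kx),\qquad \beta=dx-\psi(x)\,dy .
    \]
    Fix $\delta>0$ so small that, for all these $\eta$, we have
    $\beta(\nu)>0$, the metric $g[\beta]$ lies in $\cV$, and $\ker\beta$
    is as close as we wish to $\ker dx$.  Given a large integer $p$,
    determine $\eta>0$ by
    \[
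    \int_0^{1/k}\frac{dx}{\psi(x)}
    =\frac1{k\delta\sqrt{\eta(1+\eta)}}=p .
    \]
    Thus $\eta\to0$ as $p\to\infty$.  Define
    \[
    Y(x)=\int_{1/(2k)}^x\frac{dx'}{\psi(x')},\qquad \Theta=Y(x)-y .
    \]
    Since $Y(x+1/k)=Y(x)+p$, the function $\Theta$ maps $T^n$ to
    $\bbR/\bbZ$, and $d\Theta=\beta/\psi$.  Its level sets are graphs over
    the $(x,w)$ torus, so they are embedded tori.  By
    Lemma~\ref{th:tilt} they are minimal for $g[\beta]$.  The normal speed
    of this family,
    \[
    \phi=\frac1{d\Theta(\nu)}=\frac{\psi}{\beta(\nu)},\qquad
    c\psi\leq\phi\leq C\psi,
    \]
    is a positive Jacobi field on each of them.  Let
    $\Sigma=\{\Theta=0\}$.  By (\ref{eq:ground}) it has index zero for
    $g[\beta]$.

    Let $X$ be the inverse function of $Y$.  Then $\Sigma$ is parametrised
    by
    \[
    (t,w)\mapsto(X(t),t,w),\qquad t\in\bbR/kp\bbZ ,
    \]
    where $X'=\psi(X)$ and $X(t+p)=X(t)+1/k$.  As $|X'|\leq2\delta$, the
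    induced metric lies between $c$ and $C$ times $dt^2+|dw|^2$.  When
    $p\to\infty$, $X$ converges smoothly on bounded intervals to the
    solution $X_\infty$ of the equation with $\eta=0$.  This has
    \begin{equation}\label{eq:limit}
	X_\infty(0)=\frac1{2k},\qquad
	X_\infty'(t)=\frac{\delta}{1+(\pi k\delta t)^2}.
    \end{equation}

    Fix a smooth function $\chi(x)\geq0$ of period $1/k$ that vanishes
    near $0$ and is positive at $1/(2k)$.  Put
    \begin{equation}\label{eq:fp}
	f_p=-\chi(x)\sin^2\pi\Theta .
    \end{equation}
    This has period $1/k$ in $x$, because $p$ is an integer.  The function
    $Y$ converges smoothly on compact subsets of $(0,1/k)$ as
    $p\to\infty$.  Hence \emph{$f_p$ converges smoothly on all of $T^n$,}
    although the volume of $\Sigma$ tends to infinity.  The metrics
    $g[\beta]$ form a compact subset of $\cV$.  We can therefore fix
    $\epsilon>0$ such that the path
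    \[
    e^{2\epsilon'f_p}g[\beta],\qquad 0\leq\epsilon'\leq\epsilon,
    \]
    lies in $\cV$ for all large $p$.

    Along $\Sigma$ we have $f_p=0$, $df_p=0$ and
    $\nabla^2f_p=-2\pi^2\chi\,d\Theta\otimes d\Theta$.  By
    Lemma~\ref{th:conformal}, $\Sigma$ is minimal along the whole path.
    By (\ref{eq:ground}) its second variation at the end of the path is
    \begin{equation}\label{eq:second}
	Q_\epsilon(\phi v)=\int_\Sigma\phi^2|\nabla v|^2
	-2\pi^2(n-1)\epsilon\int_\Sigma\chi v^2 .
    \end{equation}
    For $T\geq1$ let $v(t)$ equal $1$ for $|t|\leq T$, equal $0$ for
    $|t|\geq T+1$, and be linear in between.  When $p>2T+2$ the functions
    $v_j(t)=v(t-jp)$, $0\leq j<k$, have disjoint supports on $\Sigma$.
    Both $X'$ and $\chi(X)$ have period $p$, so for each $j$
    \[
    Q_\epsilon(\phi v_j)\leq C\int_{T\leq|t|\leq T+1}X'(t)^2\,dt
    -c\epsilon\int_{-1}^1\chi(X(t))\,dt .
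    \]
    Using (\ref{eq:limit}), and changing the constants, we obtain
    \[
    \limsup_{p\to\infty}Q_\epsilon(\phi v_j)\leq CT^{-4}-c\epsilon .
    \]
    Choose $T$ to make the right side negative, and then take $p$ large.
    The form $Q_\epsilon$ is negative definite on the span of the $k$
    functions $\phi v_j$.
\end{proof}

The index can now be adjusted to an exact value.

\begin{lemma}\label{th:exact}
    Let $\Sigma$ be a minimal torus for a path of metrics in an open set
    $\cV$, with index zero at the start and greater than $k$ at the end.
    Then for some metric in $\cV$ it is minimal and nondegenerate, of
    index exactly $k$.
\end{lemma}
\begin{proof}
    The $(k+1)$st eigenvalue of the second variation is continuous along
    the path, so it vanishes at some metric $g$.  There the index $i$ and
    the nullity $z$ satisfy $0\leq k-i<z$.  Choose points
    $q_1,\dots,q_z\in\Sigma$ whose evaluation functionals form a basis of
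    the dual of the null space.  Let $W$ be a smooth function
    approximating the measure $\sum\pm\delta_{q_l}$, with exactly $k-i$
    negative signs.  On the null space the form $\int Wh^2$ is then
    nondegenerate of index $k-i$.  Hence $Q(h)+\epsilon\int Wh^2$ is
    nondegenerate of index $k$ for small $\epsilon>0$.  By
    Lemma~\ref{th:conformal} this is the second variation of $\Sigma$ in a
    metric $e^{2\epsilon f}g$, which lies in $\cV$ when $\epsilon$ is
    small.
\end{proof}

\section{Generic metrics.}
In this section we prove Theorems~\ref{th:main} and \ref{th:geod}.  Fix
coordinates $(\xi,u)$ and a Diophantine vector $\alpha$.  Let $\cU_\alpha$
be the set of metrics for which there is a smooth function
$U(\xi,\theta)$, with $U-\theta$ periodic in all variables and
$\partial_\theta U>0$, such that all the graphs
\begin{equation}\label{eq:hull}
    u=U(\xi,\alpha\cdot\xi+\theta),\qquad\theta\in\bbR,
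\end{equation}
are minimal.  The diffeomorphism $(\xi,\theta)\mapsto(\xi,U(\xi,\theta))$
carries the linear foliation of slope $\alpha$ to the foliation by these
graphs.  In particular every leaf is dense.  The union of the sets
$\cU_\alpha$, over all choices of coordinates and of $\alpha$, is $\cU$.
We use the following properties.

\begin{enumerate}
    \item[(i)] The set $\cU_\alpha$ is open.  Each $g$ in it has a unique
    minimal foliation $\cF_g$ of the form (\ref{eq:hull}), whose tangent
    planes depend continuously on $g$.

    \item[(ii)] A nondegenerate minimal torus persists under small changes
    of the metric.  It moves continuously in the smooth topology and keeps
    its index.

    \item[(iii)] For an open dense set of $g\in\cU_\alpha$ there is a
    nondegenerate minimal torus of prescribed index that is almost tangent
    to $\cF_g$.

    \item[(iv)] Minimal tori whose tangent planes converge to those of
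    $\cF_g$ converge smoothly to $\cF_g$.
\end{enumerate}

Property (i) is Lemma~\ref{th:persist}.  Property (ii) is the standard
consequence of the implicit function theorem, see \cite{Whi}.  We deduce
(iii) from the previous two sections in Lemma~\ref{th:dense}, and prove
(iv) in Lemma~\ref{th:converge}.

We need Moser's stability theorem \cite{Mos} in the following form.  Let
$\alpha$ be Diophantine.  Let $E_0(\xi,u,P)$ be a smooth integrand on
$T^n\times\bbR^{n-1}$ with positive definite Hessian in $P$.  Suppose that
all the functions $u=\alpha\cdot\xi+\theta$ solve the Euler equation of
$\int E_0(\xi,u,\nabla u)\,d\xi$.  Then there is an integer $r$ with this
property.  If a smooth integrand $E$ is sufficiently close to $E_0$ in
$C^r$ on $\{|P-\alpha|\leq1\}$, then there is a smooth $U$, with
$U-\theta$ periodic and as small as we wish in $C^1$, such that all the
functions (\ref{eq:hull}) solve the Euler equation of $E$.

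\begin{lemma}\label{th:persist}
    Property {\rm (i)} holds.
\end{lemma}
\begin{proof}
    Suppose that $U$ and $\tilde U$ both give minimal foliations for $g$.
    Let $c$ be the least number with
    $U(\xi,\theta+c)\geq\tilde U(\xi,\theta)$ everywhere.  The difference
    of the two sides is periodic, so equality holds at some point.  There
    a leaf of one foliation touches a leaf of the other from one side.  By
    the strong maximum principle these leaves coincide.  They are dense,
    so the foliations coincide.

    Given $g_0\in\cU_\alpha$, change coordinates by
    $(\xi,\theta)\mapsto(\xi,U(\xi,\theta))$ to make its foliation linear.
    This preserves the class of foliations of the form (\ref{eq:hull}).
    The volume of a graph in a metric $g$ is the integral of a smooth
    integrand $E_g(\xi,u,\nabla u)$, which has positive definite Hessian
    in $\nabla u$ and depends continuously on $g$.  By Moser's theorem
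    every $g$ near $g_0$ has a minimal foliation (\ref{eq:hull}).  Its
    slope $\nabla_\xi U+\alpha\,\partial_\theta U$ tends uniformly to
    $\alpha$ as $g\to g_0$.
\end{proof}

Measure angles in any fixed metric.  For $k\geq0$ and $j\geq1$, let
$\cO(k,j)$ be the set of $g\in\cU_\alpha$ that have a nondegenerate
minimal torus of index $k$ making an angle less than $1/j$ with $\cF_g$ at
every point.

\begin{lemma}\label{th:dense}
    The set $\cO(k,j)$ is open and dense in $\cU_\alpha$.
\end{lemma}
\begin{proof}
    It is open by (i) and (ii).  Let $\cV\subset\cU_\alpha$ be an open
    neighbourhood of a metric $g$.  Shrink it so that $\cF_{g'}$ makes an
    angle less than $1/(3j)$ with $\cF_g$ for all $g'\in\cV$.  By
    Lemma~\ref{th:close}, $\cV$ contains a fibred metric whose fibres make
    an angle less than $1/(3j)$ with $\cF_g$.  Apply
    Proposition~\ref{th:leaf} to it, with $k+1$ in place of $k$, and with
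    $\Sigma$ making an angle less than $1/(3j)$ with the fibres.
    Lemma~\ref{th:exact} then gives a metric in $\cV\cap\cO(k,j)$.
\end{proof}

\begin{lemma}\label{th:converge}
    Let $g\in\cU_\alpha$, and let $\Sigma_j$ be minimal tori whose angle
    with $\cF_g$ tends uniformly to zero.  Then the $\Sigma_j$ have
    uniformly bounded curvature, their local sheets converge smoothly to
    plaques of $\cF_g$, and every plaque is such a limit.
\end{lemma}
\begin{proof}
    Use coordinates in which $\cF_g$ is linear.  For large $j$ the
    projection of $\Sigma_j$ to the $\xi$ torus is a covering.  So each
    component of its lift to $\bbR^n$ is an entire graph $u_j(\xi)$, and
    $\nabla u_j\to\alpha$ uniformly.  The $u_j$ are uniformly Lipschitz
    solutions of one quasilinear elliptic equation with smooth periodic
    coefficients.  Interior estimates bound all derivatives of
    $\nabla u_j$, and hence $\nabla u_j\to\alpha$ in every $C^r$ norm.
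    Large discs in the linear leaves become uniformly dense in $T^n$, so
    the $\Sigma_j$ become dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
    The set $\cU$ is open by Lemma~\ref{th:persist}.  A flat metric has
    constant coefficients in suitable coordinates, and then every linear
    foliation is minimal.  The space of metrics is second countable, so
    $\cU$ is covered by countably many of the sets $\cU_\alpha$.  It is
    enough to prove that (a) and (b) are generic in each of these.

    A metric in $\bigcap_{k,j}\cO(k,j)$ satisfies (a).  Indeed, take
    $\Sigma_j$ from the definition of $\cO(k_j,j)$ and apply
    Lemma~\ref{th:converge}.

    For (b), let $\cO'(j)$ be the set of metrics in $\cU_\alpha$ that have,
    for some integer $A\geq j$, at least $F(A)$ strictly stable minimal
    tori of volume less than $A$.  This set is open by (ii).  To see that
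    it is dense, Lemma~\ref{th:close} lets us start from a fibred metric
    $g$.  Its fibres are stable by (\ref{eq:ground}).  Choose an integer
    $A\geq j$ larger than all their volumes, and a positive integer
    $N\geq F(A)$.  Put $f=\sin^2\pi Nx$.  By Lemma~\ref{th:conformal} the
    $N$ fibres on which $f$ vanishes are minimal and strictly stable for
    $e^{2\epsilon f}g$, for every $\epsilon>0$, and their volumes are
    unchanged.  A metric in $\bigcap_j\cO'(j)$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:geod}]
    Take $n=2$ and a constant sequence $k_j=k$ in (a).  The geodesics
    $\Sigma_j$ become dense, so infinitely many of them are distinct.  It
    remains to see that a torus of revolution $d\xi^2+a(\xi)^2du^2$ lies
    in $\cU$.  For $0<c<\min a$ the geodesics with Clairaut constant $c$
    form the foliation
    \[
    du=\frac{c\,d\xi}{a\sqrt{a^2-c^2}} .
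    \]
    Subtracting a periodic function of $\xi$ from $u$ makes this linear,
    with slope equal to the mean of the coefficient of $d\xi$.  The slope
    is continuous and strictly increasing in $c$, so it is Diophantine for
    some $c$.
\end{proof}

\section{Real-analytic metrics.}
The function (\ref{eq:fp}) is not analytic.  If we replace it by a
trigonometric polynomial then the leaf $\Sigma$ is no longer minimal, and
we have to find a geodesic near it by estimates that are uniform in its
length.  In this section $n=2$.  We keep the notation of
Section~\ref{sec:leaf}, with $k$ and $\delta$ fixed.

\begin{lemma}\label{th:poly}
    There are a trigonometric polynomial $f$, a sequence of integers
    $p\to\infty$ and numbers $\epsilon_p\to0$ such that
    $e^{2\epsilon_pf}g[\beta]$ has a nondegenerate simple closed geodesic
    of index $k$.
\end{lemma}
\begin{proof}
    The one-form obtained by contracting $\nu$ with the area form is
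    closed.  On the universal cover write it as $\pm d\sigma$.  Then
    $(\sigma,\Theta)$ are coordinates in which
    \[
    g[\beta]=d\sigma^2+\phi^2d\Theta^2,\qquad\partial_\Theta=\phi\,\nu .
    \]
    Let $\ell$ be the length of $\Sigma$.  The strip $|\Theta|<1/2$, taken
    modulo $\sigma\mapsto\sigma+\ell$, embeds in $T^2$.  Choose $\sigma=0$
    at the point of $\Sigma$ where $x=0$.  Put
    \[
    \phi_0(\sigma)=\phi(\sigma,0),\qquad
    R=\int_0^\ell\phi_0^{-2}d\sigma,\qquad
    ds=\frac{d\sigma}{R\phi_0^2} .
    \]
    Thus $s$ identifies $\Sigma$ with $\bbR/\bbZ$.  Along $\Sigma$,
    $d\sigma$ is comparable to $dt$ and $\phi_0$ is comparable to
    $\psi(X)=X'$.  Also $\log\psi(X(t))$ has bounded derivative, and
    $\min\psi\to0$.  It follows that
    \begin{equation}\label{eq:R}
	R\to\infty,\qquad R\phi_0^2\geq c,\qquad
	\int_0^\ell\phi_0\,d\sigma\leq C .
    \end{equation}
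    We will take $\epsilon_p=\lambda/R$ for a fixed $\lambda$.

    First consider the smooth function $f_p$.  By (\ref{eq:second}) the
    second variation of $\Sigma$ satisfies
    \begin{equation}\label{eq:hill}
	R\,Q_{\lambda/R}(\phi v)=\int v_s^2\,ds-\lambda\int v^2\,d\mu_p,
	\qquad d\mu_p=2\pi^2\chi\,d\sigma .
    \end{equation}
    The measure $\mu_p$ is carried by $k$ arcs of bounded length on which
    $\phi_0\geq c$.  In the variable $s$ these arcs have length $O(1/R)$,
    and each has mass between $c$ and $C$.  The $k$ gaps between them have
    comparable lengths in $s$, because $\psi(X(t))$ has period $p$.  The
    same holds for the two halves of the gap containing $s=0$, because
    $\psi$ is even.  Along a subsequence, therefore,
    \[
    \mu_p\to\sum_{j=1}^km_j\delta_{s_j},
    \]
    with $m_j>0$ and with distinct points $s_j\neq0$.

    For the limit of the form (\ref{eq:hill}), the space $H^1(\bbR/\bbZ)$
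    is the orthogonal sum of the functions vanishing at every $s_j$ and
    the functions that are linear between consecutive $s_j$.  The form is
    positive definite on the first summand.  Fix $\lambda$ so large that
    it is negative definite on the second.  The limit is then
    nondegenerate of index $k$.  The forms (\ref{eq:hill}) converge to it
    in norm, so for large $p$ the geodesic $\Sigma$ has index $k$.  The
    monodromy matrices of $v_{ss}+\lambda\mu_pv=0$, acting on $(v,v_s)$,
    converge to that of the limit equation, which does not have $1$ as an
    eigenvalue.

    Now let $f$ be any smooth function with $\|f-f_p\|_{C^3}\leq1$.  A
    graph $\Theta(\sigma)$ is a geodesic of $e^{2\lambda f/R}g[\beta]$
    when it is an extremal of
    $R\int e^{\lambda f/R}\sqrt{1+\phi^2\Theta'^2}\,d\sigma$.  In
    Hamiltonian form the equations are
    \[
    \Theta'=\partial_JK,\qquad J'=-\partial_\Theta K,\qquad
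    K=-R\sqrt{e^{2\lambda f/R}-\frac{J^2}{R^2\phi^2}} .
    \]
    We work in the region $|\Theta|,|J|\leq1/4$.  Since
    $\partial_\Theta=\phi\nu$, and since $\phi$ and $\nu$ have uniformly
    bounded derivatives on $T^2$, we have
    \[
    |\partial_\Theta^i\phi|\leq C\phi,\qquad
    |\partial_\Theta^if|\leq C\phi\,\|f\|_{C^i}\qquad(1\leq i\leq3).
    \]
    In particular $\phi$ is comparable to $\phi_0$ in our region.  By
    (\ref{eq:R}) the expression under the square root in $K$ is
    $1+O(1/R)$.  The chain rule now shows that the derivatives of $K$ in
    $(\Theta,J)$, of orders one to three, are bounded by $Ca(\sigma)$,
    where
    \[
    a=\phi_0+\frac1{R\phi_0^2},\qquad\int_0^\ell a\,d\sigma\leq C .
    \]
    It also shows that replacing $f$ by $f_p$ changes the derivatives of
    orders one and two by at most $C\|f-f_p\|_{C^2}\,a(\sigma)$.  The
    constants here depend on $\lambda$ but not on $p$.

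    For $f=f_p$ the origin is a stationary solution.  By Gronwall's
    inequality the period map $\Pi_f$, from $\sigma=0$ to $\sigma=\ell$,
    is defined on a fixed ball about the origin when $\|f-f_p\|_{C^3}$ is
    small, and there
    \[
    \|\Pi_f\|_{C^2}\leq C,\qquad
    \|\Pi_f-\Pi_{f_p}\|_{C^1}\leq C\|f-f_p\|_{C^2} .
    \]
    The linearised equations for $f_p$ at the origin are
    $v'=J/(R\phi_0^2)$ and $J'=-2\pi^2\lambda\chi v$.  Hence
    $D\Pi_{f_p}(0)$ is the monodromy matrix above, and
    $D\Pi_{f_p}(0)-{\rm id}$ has a uniformly bounded inverse.  By the
    implicit function theorem there is $\kappa>0$, independent of $p$,
    such that $\Pi_f$ has a nondegenerate fixed point near the origin
    whenever $\|f-f_p\|_{C^3}<\kappa$.  This point depends continuously on
    $f$.

    The corresponding closed geodesic is nondegenerate.  It is a graph in
    the strip $|\Theta|<1/2$, so it is simple.  Its index is constant
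    along the segment from $f_p$ to $f$, so it equals $k$.  Finally the
    $f_p$ converge smoothly, and so a single trigonometric polynomial $f$
    satisfies $\|f-f_p\|_{C^3}<\kappa$ for all large $p$.
\end{proof}

Write $\|\cdot\|_\rho$ for the supremum norm of a holomorphic extension to
the complex strip $|{\rm Im}\,\xi|,|{\rm Im}\,u|<\rho$.  Fix a flat metric
$g_1$, in coordinates where it is constant, and a constant vector field
$V=\partial_\xi+\alpha\partial_u$ with $\alpha$ Diophantine.  Call a
real-analytic metric $g$ \emph{$\rho$-adapted} if the integral curves of
$V$ are affinely parametrised geodesics and $\|g-g_1\|_\rho<c_1$.  Here
$c_1>0$ is small enough that $g^{-1}$ and the unit normal $\nu$ to $V$
extend boundedly and holomorphically to the strip.

We use Kolmogorov's theorem \cite{Kol}, see also \cite{Chi}, in this form.
Let $g$ be $\rho$-adapted and let $0<\rho'<\rho\leq1$.  If $g'$ is
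real-analytic and $\|g'-g\|_\rho$ is small enough, then there is a
real-analytic diffeomorphism $\Phi$ such that $\Phi^*g'$ is
$\rho'$-adapted, and $\|\Phi^*g'-g\|_{\rho'}\to0$ as
$\|g'-g\|_\rho\to0$.  To match the usual statement, note that $|V|$ is
constant because the orbits are dense.  The form $g(V,\cdot)$ is then
closed.  Translating the momentum by this form puts the geodesic
Hamiltonian in Kolmogorov's normal form
$\frac12|V|^2+P(V)+\frac12|P|^2$, whose quadratic part is positive
definite.  The map $\Phi$ is the projection to $T^2$ of the
parametrisation of the perturbed invariant torus.

\begin{proof}[Proof of Theorem~\ref{th:analytic}]
    Choose $1=\rho_1>\rho_2>\dots>1/2$.  Suppose that $g_k$ is
    $\rho_k$-adapted, as $g_1$ is.  We change it in three steps.  First
    close up the foliation as in Lemma~\ref{th:close}, with $\alpha'$
    close to $\alpha$.  Next tilt it as in Section~\ref{sec:leaf}, with
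    $\delta$ small.  Finally multiply by the factor $e^{2\epsilon_pf}$ of
    Lemma~\ref{th:poly}, with $p$ large.  The forms $\beta$ and the
    function $f$ have trigonometric polynomials as coefficients, and the
    normal field $\nu$ is the same in both tilts.  So each step can be
    made as small as we wish in $\|\cdot\|_{\rho_k}$.

    The resulting metric $g_k'$ has a nondegenerate simple closed geodesic
    of index $k$.  So does $g_{k+1}=\Phi^*g_k'$, which is
    $\rho_{k+1}$-adapted and as close as we wish to $g_k$ in
    $\|\cdot\|_{\rho_{k+1}}$.  By (ii), the existence of such a geodesic
    persists on a closed $\|\cdot\|_{1/2}$ ball about $g_{k+1}$.  Make the
    later steps summable, and so small that all later metrics stay in this
    ball.  Then the $g_k$ converge in $\|\cdot\|_{1/2}$ to a real-analytic
    metric, as close as we wish to $g_1$, which has a simple closed
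    geodesic of index $k$ for every $k\geq1$.
\end{proof}

\end{document}
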